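# Implementation by Dominance Solvable Mechanisms is Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a social choice function on a finite environment can be implemented by a finite deterministic mechanism through iterated elimination of weakly dominated strategies. This holds for six agents and five states, with preferences given by weak orders. If the number of rounds of elimination is bounded by any fixed $k\ge2$, it holds for two agents with strict preferences.

## Introduction

Dominance solvable mechanisms go back to the sophisticated voting of Farquharson [Far69] and were studied in general form by Moulin [Mou79]. To our knowledge, the problem of characterizing the social choice functions they implement has remained open since then.

A social choice function prescribes an outcome for each state of the world. The agents know the state, which determines their preferences, but the designer does not. The designer therefore sets up a *mechanism*: each agent picks a strategy, and a fixed table turns the strategies into an outcome. The agents discard their weakly dominated strategies, then those which have become dominated, and so on. The mechanism implements the function if, in every state, only the prescribed outcome remains.

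This is much more permissive than implementation in dominant strategies. For example, voting by veto and voting by binary choices are dominance solvable [Mou79]. However, the designer can no longer restrict attention to mechanisms in which agents report their preferences. A strategy that nobody ever plays may be needed to start a chain of eliminations.

A usable characterization should at least solve the following problem.

**Dominance Implementation:** given finitely many agents, outcomes and states, and a social choice function, decide whether some finite mechanism implements it by iterated elimination of weakly dominated strategies.

**Our contribution.** We prove that Dominance Implementation is undecidable for six agents and five states (Theorem 3.1). Hence there is no effective characterization of the implementable functions, and no computable bound on the number of strategies they require. The result does not depend on the order of elimination. It remains true when strategies may be dominated by mixed strategies (Theorem 5.1).

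We first reduce the periodic domino problem to a problem about colored tables (Theorem 2.2), and then reduce that problem to Dominance Implementation. The difficulty in the second reduction is that the designer may use any number of rounds, and a domination found in a late round says nothing about strategies already removed. Lemma 3.4 overcomes this by extracting, from an elimination of any length, a part of the mechanism on which a single round suffices.

That lemma uses states in which some agents are indifferent among all outcomes. For strict preferences, we prove that implementation within $k$ rounds is undecidable for two agents and every fixed $k\geq 2$ (Theorem 4.1). We do not settle the case of strict preferences with unboundedly many rounds.

**Related work.** Characterizations are known for game trees. Herrero and Srivastava treat implementation by backward induction [HS92], and Horan treats sophisticated voting on agendas [Hor12]. With strict preferences and finitely many states, implementation by backward induction is decidable: the implementable functions form a finite set, generated from the constants by letting one agent choose between two functions.

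If the designer may use lotteries and small fines, Abreu and Matsushima show that, with at least three agents and under mild assumptions, every social choice function is implementable by iterated weak dominance [AM94]. Our setting has neither instrument. See [Jac01] for a survey.

Implementation after one round of elimination was studied by Börgers [Bör91] and Jackson [Jac92]. The closest earlier result is due to Carroll [Car14]. He shows that one-round implementation of a social choice *correspondence* may require arbitrarily many strategies, even for two agents with two types each. Our table problem is a combinatorial version of his two-by-two setting. Our theorems concern single-valued functions and iterated elimination, and they exclude every computable bound, even one that depends on the number of outcomes.

We use a technique from Gimbert's undecidability proof for distributed games [Gim22]: two groups of three players index the two coordinates of a finite colored table subject to local constraints. There the constraints are checked by concurrent queries. Here they must follow from preference orders alone.

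**Organisation of the paper.** Section 1 gives the definitions. Section 2 introduces the Ordered Table Problem and proves it undecidable. Section 3 proves the main theorem. Section 4 treats strict preferences and Section 5 treats mixed strategies.

## 1. Dominance Solvable Mechanisms

### 1.1 Environments and mechanisms

An *environment* consists of agents $1,\dots,n$, a finite set $A$ of outcomes and a finite set $\Theta$ of states. In each state $\theta$, each agent $i$ has a complete and transitive preference $\succeq_i^\theta$ on $A$. The preference is *strict* if it is a linear order. The agent is *unconcerned* at $\theta$ if it is indifferent among all outcomes. A *social choice function* is a map $f:\Theta\to A$.

**Definition 1.1.** A *mechanism* consists of a finite nonempty set $M_i$ of strategies for each agent $i$, and a map $g:M\to A$, where $M=\prod_i M_i$.

### 1.2 Eliminating dominated strategies

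Fix a mechanism and a state $\theta$. A *box* is a nonempty product $S=\prod_i S_i\subseteq M$. For $m,m'\in M_i$, we say that $m'$ *covers* $m$ on $S$ if
$$g(m',v)\succeq_i^\theta g(m,v)\qquad\text{for all } v\in \textstyle\prod_{j\ne i}S_j .$$
If moreover one of these comparisons is strict, then $m'$ *dominates* $m$ on $S$.

An *elimination sequence* is a sequence of boxes $M=S^0\supseteq\dots\supseteq S^\ell$ in which every strategy of $S_i^{t-1}\setminus S_i^t$ is dominated on $S^{t-1}$ by a member of $S_i^{t-1}$. It is *complete* if no further strategy can be removed. An unconcerned agent never loses a strategy.

Removing all dominated strategies of all agents in each round gives boxes $M^0(\theta),M^1(\theta),\dots$, which stabilize at a box $M^\infty(\theta)$.

**Definition 1.2.** The mechanism *implements* $f$ if, for every state $\theta$, the map $g$ is constantly $f(\theta)$ on $M^\infty(\theta)$. It implements $f$ *in $k$ rounds* if this already holds on $M^k(\theta)$.

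We will often use the following standard fact.

**Lemma 1.3.** *Let $S^0,\dots,S^\ell$ be an elimination sequence.*

1. *For $1\le t\le \ell$, every strategy in $M_i$ is covered on $S^{t-1}$ by a member of $S_i^t$.*
2. *For $0\le t\le\ell$, a strategy dominated on $S^t$ by a member of $M_i$ is dominated on $S^t$ by a member of $S_i^t$.*

*Proof.* Domination on $S^{t-1}$ is a strict partial order on the finite set $S_i^{t-1}$, and its maximal elements belong to $S_i^t$. So each member of $S_i^{t-1}$ is covered on $S^{t-1}$ by a member of $S_i^t$. Covering is transitive and passes to smaller boxes, which gives (1) by induction. Statement (2) is trivial for $t=0$. Otherwise, apply (1) to the dominating strategy. ∎

**An example.** Take three outcomes $b,z,o$ and two agents, a *mover* and a *tester*. The mover proposes $b$ or $z$. The tester plays *go*, which accepts the proposal, or *stop*, which yields $o$.

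Suppose that the mover ranks $b\succ z\succ o$ and the tester ranks $z\succ o\succ b$. The first round removes the proposal $z$, and the second removes *go*. The outcome is $o$, although both agents prefer $z$. The tester never gives up $z$ on its own, so the mover has to get rid of it first. Section 3 shows that this phenomenon constrains every mechanism with such an outcome.

**The decision problem.** An instance of Dominance Implementation is an environment with a social choice function $f$, all given explicitly. The question is whether some mechanism implements $f$. A given mechanism can be checked in finite time, so the positive instances are recursively enumerable.

## 2. The Ordered Table Problem

There are two *row types* $\mathsf r_0,\mathsf r_1$ and two *column types* $\mathsf c_0,\mathsf c_1$. Let $\Lambda$ be the set of these four types.

**Definition 2.1 (Ordered Table Problem).** An instance consists of a finite set of *colors*
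$$C=C_{00}\sqcup C_{01}\sqcup C_{10}\sqcup C_{11}$$
and a linear order $>_\lambda$ on $C$ for each $\lambda\in\Lambda$. The question is whether there are finite nonempty sets $X=X_0\sqcup X_1$ and $Y=Y_0\sqcup Y_1$ and a table $h:X\times Y\to C$ such that, for all $p,q\in\{0,1\}$:

- **(T1)** $h(X_p\times Y_q)\subseteq C_{pq}$;
- **(T2)** for each $x\in X_{1-p}$ there is $x'\in X_p$ with $h(x',y)>_{\mathsf r_p}h(x,y)$ for all $y\in Y$;
- **(T3)** for each $y\in Y_{1-q}$ there is $y'\in Y_q$ with $h(x,y')>_{\mathsf c_q}h(x,y)$ for all $x\in X$.

Such a table is a *solution*. In a solution, all four sets $X_p,Y_q$ are nonempty. A color in $C_{pq}$ is said to have the types $\mathsf r_p$ and $\mathsf c_q$.

**An example.** A solution with two rows and two columns is a mechanism in which two agents report their types and truth is dominant. In a larger solution, improving a row for $\mathsf r_1$ and then for $\mathsf r_0$ need not lead back to the original row. Repeated improvements may run through a long cycle of rows, and likewise for columns. The product of two such cycles is a torus.

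The *periodic domino problem* takes as input tiles $1,\dots,N$ and two binary relations $H,V$ on them. It asks for a doubly periodic labeling of $\mathbb Z^2$ by tiles in which horizontally consecutive tiles are in $H$ and vertically consecutive tiles are in $V$. Gurevich and Koryakov proved that it is undecidable [GK72]. This is the only external result our proofs use.

**Theorem 2.2.** *The periodic domino problem effectively reduces to the Ordered Table Problem.*

*Proof.* Call $(i,j)\in\mathbb Z^2$ *even* if $i+j$ is even, and *odd* otherwise. After the change of coordinates $(u,v)\mapsto(u+v,u-v)$, a tiling is a labeling $\tau$ of the even points such that
$$
\begin{aligned}
(\tau(i-1,j-1),\,\tau(i,j))&\in H &&\text{for even }(i,j),\\
(\tau(i-1,j),\,\tau(i,j-1))&\in V &&\text{for odd }(i,j).
\end{aligned}\tag{1}
$$
From now on, *periodic* means invariant under $(P,0)$ and $(0,P)$ for some even $P>0$. This is equivalent to being doubly periodic.

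Let $C_{pq}$ consist of the tuples $(p,q,\alpha,\beta)$ with $(\alpha,\beta)\in H$ if $p=q$, and with $(\alpha,\beta)\in V$ if $p\ne q$. Each $\lambda\in\Lambda$ gives such a color an integer *score* $\varphi_\lambda$, as follows.

| | color not of type $\lambda$ | color of type $\lambda$ |
|---|:---:|:---:|
| $\lambda$ a row type, $p=q$ | $\beta$ | $-\alpha$ |
| $\lambda$ a row type, $p\neq q$ | $-\beta$ | $\alpha$ |
| $\lambda$ a column type, $p=q$ | $-\beta$ | $\alpha$ |
| $\lambda$ a column type, $p\neq q$ | $\alpha$ | $-\beta$ |

The order $>_\lambda$ ranks colors by score. Among colors of equal score it puts those of type $\lambda$ above the others, and it breaks the remaining ties arbitrarily. Thus, if $a$ has type $\lambda$ and $b$ does not,
$$a>_\lambda b\iff\varphi_\lambda(a)\ge\varphi_\lambda(b).\tag{2}$$

A *coloring* assigns to each $(i,j)\in\mathbb Z^2$ a color $(i\bmod2,\ j\bmod2,\ \alpha(i,j),\ \beta(i,j))$. It is *increasing* if each step from $(i,j)$ to $(i+1,j)$ goes up in the order of the row type of its target, and each step from $(i,j)$ to $(i,j+1)$ goes up in the order of the column type of its target.

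**Lemma 2.3.** *A coloring is increasing if and only if, at every even point $(i,j)$,*
$$\beta(i,j)=\alpha(i+1,j)=\alpha(i+1,j+1)=\beta(i,j+1).\tag{3}$$

*Proof.* Every step is a side of a unit square whose lowest corner $(i,j)$ is even. By (2), the four sides of such a square impose these conditions:
$$
\begin{aligned}
(i,j)\to(i+1,j):&\qquad \beta(i,j)\le\alpha(i+1,j),\\
(i+1,j)\to(i+1,j+1):&\qquad \alpha(i+1,j)\le\alpha(i+1,j+1),\\
(i,j+1)\to(i+1,j+1):&\qquad -\beta(i,j+1)\le-\alpha(i+1,j+1),\\
(i,j)\to(i,j+1):&\qquad -\beta(i,j)\le-\beta(i,j+1).
\end{aligned}
$$
They form a cycle of inequalities, so together they are equivalent to (3). ∎

Given a coloring satisfying (3), let $\tau(i,j)$ be the common value in (3). The pair $(\alpha(i,j),\beta(i,j))$ is then the pair displayed in (1), so $\tau$ is a tiling. Conversely, the pairs in (1) turn a tiling into a coloring satisfying (3). Both constructions preserve periodicity.

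It remains to compare periodic increasing colorings with solutions. Such a coloring, of period $P$, is a solution with $X=Y=\mathbb Z/P\mathbb Z$, split by parity.

Conversely, take a solution $h$ and choose for every row $x$ a row $x'$ as in (T2). Since $X$ is finite, the map $x\mapsto x'$ has a cycle. This gives a periodic sequence $(x_i)_{i\in\mathbb Z}$ with $x_i\in X_{i\bmod 2}$ and $x_{i+1}=x_i'$. Obtain $(y_j)_{j\in\mathbb Z}$ from (T3) in the same way. Then $(i,j)\mapsto h(x_i,y_j)$ is a periodic increasing coloring. This proves Theorem 2.2. ∎

**Adding a border.** We prepare two facts about an arbitrary instance, for use in the next sections.

Add five *border colors* $w_{pq}$, where $p,q\in\{0,1,*\}$ and at least one index is $*$. Let $D$ be the enlarged set of colors. Every element of $D$ has two indices, those of a color in $C_{pq}$ being $p$ and $q$. For $p,q\in\{0,1\}$, let $B_{\mathsf r_p}$ be the set of elements with first index $p$, and let $B_{\mathsf c_q}$ be the set of elements with second index $q$. Put $Z_\lambda=D\setminus B_\lambda$. Then
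$$B_{\mathsf r_p}\cap B_{\mathsf c_q}=C_{pq}.$$

Extend $>_\lambda$ to $D$ by placing the border colors below $C$, with the border colors in $B_\lambda$ above those in $Z_\lambda$.

A solution $h$ extends to a *bordered table* with one more row $*$ and one more column $*$:
$$h(x,*)=w_{p*}\ \ (x\in X_p),\qquad h(*,y)=w_{*q}\ \ (y\in Y_q),\qquad h(*,*)=w_{**}.$$
By a *$\lambda$-line* we mean any row if $\lambda$ is a row type, and any column if $\lambda$ is a column type.

**Lemma 2.4.** *In a bordered table, every $\lambda$-line either has all its entries in $B_\lambda$, or is entrywise strictly below such a line for $>_\lambda$.*

*Proof.* By symmetry, let $\lambda=\mathsf r_p$. The rows of $X_p$ have all their entries in $B_\lambda$. A row of $X_{1-p}$ is below the row given by (T2), since $w_{p*}>_\lambda w_{1-p,*}$ in the new column. The row $*$ is below every row of $X_p$. ∎

The second fact recovers a solution from a table that may also contain other outcomes.

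**Lemma 2.5.** *Let $A\supseteq D$, and extend each $>_\lambda$ to a linear order on $A$ with $D$ above $A\setminus D$. Let $G$ be a finite table with entries in $A$, at least one of them in $D$. Suppose that, for every $\lambda$, each $\lambda$-line of $G$ is entrywise $\le_\lambda$ some $\lambda$-line with no entry in $Z_\lambda$. Then the instance has a solution.*

*Proof.* Let $\sigma_\lambda$ map each $\lambda$-line to a line as in the hypothesis. Take $(x,y)$ with $G(x,y)\in D$. Define rows $x_0,x_1,\dots$ by applying $\sigma_{\mathsf r_0},\sigma_{\mathsf r_1},\sigma_{\mathsf r_0},\dots$ successively to $x$, so that $x_0=\sigma_{\mathsf r_0}(x)$. Define columns $y_0,y_1,\dots$ from $y$ in the same way.

The set $D$ is upward closed in all four orders. Induction on $i$ gives $G(x_i,y)\in D$, and then induction on $j$ gives $G(x_i,y_j)\in D$. With $p=i\bmod2$ and $q=j\bmod2$, this entry avoids $Z_{\mathsf r_p}$ and $Z_{\mathsf c_q}$, so it lies in $C_{pq}$.

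Let $X_p=\{x_i: i\equiv p \bmod 2\}$ and $Y_q=\{y_j:j\equiv q\bmod 2\}$. The classes $C_{pq}$ are disjoint, so $X_0\cap X_1=Y_0\cap Y_1=\emptyset$, and (T1) holds. The steps $x_i\mapsto x_{i+1}$ and $y_j\mapsto y_{j+1}$ give (T2) and (T3). The comparisons are strict because the compared colors lie in different classes. ∎

## 3. Undecidability of Dominance Implementation with Six Agents

This section proves our main theorem.

**Theorem 3.1.** *The Ordered Table Problem effectively reduces to Dominance Implementation with six agents and five states. In particular, the latter problem is undecidable.*

From an instance of the Ordered Table Problem we build an environment and a function $f$ with the following property.

**Lemma 3.2.** *The following are equivalent.*

1. *The instance has a solution.*
2. *Some mechanism implements $f$ in two rounds, and at each state $\theta$ every complete elimination sequence of this mechanism leaves only the outcome $f(\theta)$.*
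3. *Some mechanism has, at each state $\theta$, at least one elimination sequence that leaves only the outcome $f(\theta)$.*

Implementability follows from (2) and implies (3), so the lemma proves the theorem. It does so for every convention on the order of elimination.

**Corollary 3.3.** *Even with six agents and five states, no computable function of the number of outcomes bounds the number of strategies needed for the implementable functions. The non-implementable instances are not recursively enumerable.*

*Proof.* A computable bound would allow an exhaustive search. An enumeration of the negative instances could be run alongside that of the positive ones. Either would decide the problem. ∎

### 3.1 From a table problem to an environment

**Agents and outcomes.** There are a row agent, a column agent, and one *tester* for each $\lambda\in\Lambda$. The *mover* of $\lambda$ is the row agent if $\lambda$ is a row type, and the column agent otherwise. The outcomes are $A=D\cup\{o\}$, with $o$ new. Extend each $>_\lambda$ to $A$ by placing $o$ last.

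**Four test states.** Each $\lambda\in\Lambda$ is a state, in which:

- the mover of $\lambda$ has the preference $>_\lambda$;
- the tester of $\lambda$ has a strict preference with $Z_\lambda$ above $o$ and $o$ above $B_\lambda$;
- the other four agents are unconcerned.

We set $f(\lambda)=o$.

**A fifth state.** One more state $\psi$ excludes the constant mechanism. At $\psi$ all agents share a strict preference which ranks $w_{**}$ first, then the other border colors, then $C$, and $o$ last. We set $f(\psi)=w_{**}$.

### 3.2 Proof of Lemma 3.2

It is clear that (2) implies (3).

**From a solution to a mechanism.** Assume (1), and let $h$ be the bordered table of a solution. The row agent picks a row $x$, the column agent picks a column $y$, and each tester plays *go* or *stop*. The outcome is $h(x,y)$ if all testers play *go*, and $o$ otherwise.

At $\psi$, the strategies $*$ and *go* cover all other strategies of their owners on the whole mechanism, so they are never removed. Together they yield $w_{**}$, and any deviation from this profile is strictly worse. Hence they dominate all other strategies on every box of an elimination sequence. Only $w_{**}$ remains after one round, or at the end of any complete sequence.

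Now let $S$ be a box of an elimination sequence at a state $\lambda$. The four unconcerned agents have all their strategies in $S$. We make two observations.

- If the tester of $\lambda$ still has *go*, then every line of the mover that is not entirely in $B_\lambda$ is dominated on $S$. Indeed, the line given by Lemma 2.4 is strictly better when all testers play *go*, and both lines give $o$ otherwise.
- If all remaining lines of the mover are entirely in $B_\lambda$, then *stop* dominates *go* on $S$ for the tester of $\lambda$.

By Lemma 1.3(2), this tester has lost *go* after two rounds, and also at the end of any complete sequence. The outcome is then $o$. This proves (2).

**From a mechanism to a solution.** Assume (3), and let $(M,g)$ be the mechanism. We will fix the strategies of the testers one at a time, using the next lemma.

For a given $\lambda$, write profiles as $(m,s,v)$. Here $m$ is the strategy of the mover, $s$ is that of the tester, and $v$ lists the strategies of the four unconcerned agents.

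**Lemma 3.4.** *Let $\lambda\in\Lambda$, and let $W$ be a set of profiles of the four agents unconcerned at $\lambda$. Suppose that $g$ takes a value in $D$ at some profile with $v\in W$. Then the tester has a strategy $s$ such that:*

- **(a)** *$g(m,s,v)\in D$ for some $m$ and some $v\in W$;*
- **(b)** *for every strategy $m$ of the mover there is a strategy $m'$ such that, for all $v\in W$,*
$$g(m',s,v)\ge_\lambda g(m,s,v)\qquad\text{and}\qquad g(m',s,v)\notin Z_\lambda .$$

*Proof.* Take an elimination sequence $(S^t)$ at $\lambda$ that leaves only $o$. Every $v\in W$ is available in every box of this sequence. Let $t$ be least such that no profile of $S^t$ with $v\in W$ has its outcome in $Z_\lambda$. Such a $t$ exists because $o\notin Z_\lambda$.

If $t=0$, choose any $s$ satisfying (a). Then (b) holds with $m'=m$.

If $t>0$, there is a profile $(m_0,s_0,v_0)\in S^{t-1}$ with $v_0\in W$ and outcome in $Z_\lambda$. By Lemma 1.3(1), the tester has a strategy $s$ in $S^t$ that covers $s_0$ on $S^{t-1}$. The tester ranks $Z_\lambda$ above everything else, so $g(m_0,s,v_0)\in Z_\lambda\subseteq D$. This gives (a).

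Let $m$ be any strategy of the mover, possibly one already removed. By Lemma 1.3(1), some strategy $m'$ in $S^t$ covers it on $S^{t-1}$. Since $s$ and all $v\in W$ are available in $S^{t-1}$, the inequality in (b) holds. Moreover $(m',s,v)\in S^t$, so its outcome is outside $Z_\lambda$ by the choice of $t$. ∎

List the types as $\lambda_1,\dots,\lambda_4$. For $l=1,\dots,4$, apply Lemma 3.4 to $\lambda_l$ to obtain a strategy $s_l$ of its tester. As $W$, use the set $W_l$ of all profiles of the unconcerned agents in which the earlier testers play $s_1,\dots,s_{l-1}$.

The hypothesis of the lemma holds for $l=1$ because $f(\psi)\in D$ is a value of $g$. For $l>1$ it is conclusion (a) of the previous step.

Now consider the table
$$G(x,y)=g(x,y,s_1,s_2,s_3,s_4),$$
indexed by all strategies of the row agent and the column agent. By (a) at the last step, $G$ has an entry in $D$. Each $W_l$ contains every profile made of the three chosen strategies of the other testers and an arbitrary strategy of the other mover. So (b) gives the hypothesis of Lemma 2.5 for $\lambda_l$.

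By Lemma 2.5 the instance has a solution. This proves Lemma 3.2, and with it Theorem 3.1. ∎

## 4. Two Agents with Strict Preferences and Boundedly Many Rounds

When the number of rounds is bounded, each mover can serve as the tester of the other, and indifference is not needed.

**Theorem 4.1.** *For every fixed $k\ge2$, it is undecidable whether a social choice function is implementable in $k$ rounds. This holds for two agents, five states and strict preferences.*

We reduce from the Ordered Table Problem. A chain of outcomes, ranked as in Rosenthal's centipede game [Ros81], will use up all rounds but the first.

### 4.1 The environment

The agents are the row agent and the column agent. For $\lambda\in\Lambda$, the mover is as before and the tester is the other agent. The outcomes are the elements of $D$ and the *exits* $a_2,\dots,a_k,b_2,\dots,b_k$.

If $\lambda$ is a row type, set $f(\lambda)=a_k$. The preferences at $\lambda$ begin as follows, with indices above $k$ omitted:
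$$
\begin{aligned}
\text{mover:}&\quad D\succ a_3\succ a_2\succ a_5\succ a_4\succ\cdots\\
\text{tester:}&\quad Z_\lambda\succ a_2\succ B_\lambda\succ a_4\succ a_3\succ a_6\succ a_5\succ\cdots
\end{aligned}
$$
Both preferences end with $b_2\succ\dots\succ b_k$. The mover orders $D$ by $>_\lambda$. The tester orders each of $Z_\lambda$ and $B_\lambda$ in any linear way.

If $\lambda$ is a column type, use the same definition with the letters $a$ and $b$ exchanged.

At the fifth state $\psi$, both agents order $D$ as at the state $\psi$ of Section 3, followed by
$$a_2\succ\dots\succ a_k\succ b_2\succ\dots\succ b_k.\tag{4}$$
Again $f(\psi)=w_{**}$.

For a row type $\lambda$, define *levels* $L_0=Z_\lambda$, $L_1=B_\lambda$ and $L_j=\{a_j\}$ for $2\le j\le k$. For a column type, use $b_j$ instead. Say that the tester *owns* the even levels and the mover owns the odd ones. The preferences at $\lambda$ have two properties.

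- **(P1)** The set $U_j=L_0\cup\dots\cup L_j$ is upward closed for the owner of level $j$.
- **(P2)** For $j\ge2$, the owner of level $j$ prefers the exit in $L_j$ to every outcome in $L_{j-1}$.

### 4.2 Proof of Theorem 4.1

We show that $f$ is implementable in $k$ rounds exactly when the instance has a solution.

**From a solution to a mechanism.** Take a bordered table. The row agent picks a row, an exit $a_j$ with $j$ odd, or an exit $b_j$ with $j$ even. The column agent picks a column or one of the remaining exits. If neither picks an exit, the outcome is the table entry. Otherwise it is the lowest of the chosen exits in the order (4).

At $\psi$, the line $*$ of each agent dominates all its other strategies. So one round gives $w_{**}$.

Consider a state $\lambda$. Call an exit *foreign* if it belongs to no level. A foreign exit is dominated by any line of the same agent. Against a line it is strictly worse. Against an exit $e$, it changes the outcome only when it is lower than $e$ in (4), and then it is also worse than $e$ at $\lambda$. So the first round removes all foreign exits. By Lemma 2.4, it also removes the mover's lines that are not entirely in $B_\lambda$.

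Give level $0$ to the tester's lines, level $1$ to the mover's remaining lines, and level $j$ to the exit in $L_j$. Each of these strategies belongs to the owner of its level. The outcome of two such strategies lies in $L_j$, where $j$ is the larger of their levels.

We claim that, for $1\le t\le k$, every profile in $M^t(\lambda)$ contains a strategy of level at least $t$. This holds for $t=1$.

Let $t\geq2$, and suppose the claim holds for $t-1$ but fails for a profile of $M^t(\lambda)$. In this profile, the owner of level $t$ plays a strategy $m$ of level at most $t-2$, and its opponent plays at level $t-1$. Pairing them with $m$, we see that all strategies of the opponent in $M^{t-1}(\lambda)$ have level at least $t-1$. Against level $t-1$, the exit in $L_t$ is strictly better than $m$, by (P2). The opponent's other levels are at least $t+1$, and against them the two strategies give the same outcome. By Lemma 1.3(2), $m$ is removed in round $t$, a contradiction.

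For $t=k$, the claim says that only $f(\lambda)$ remains.

**From a mechanism to a solution.** Let $g$ implement $f$ in $k$ rounds, and view $g$ as a table. Fix $\lambda$. We show that no line of the mover in $M^1(\lambda)$ has an entry in $Z_\lambda$.

Suppose that one does. Cover the tester's strategy at this entry using Lemma 1.3(1). By (P1), we obtain a profile in $M^1(\lambda)$ with outcome in $U_0$.

Now let $1\le t<k$, and take a profile in $M^t(\lambda)$ with outcome in $U_{t-1}$. Replace the strategy of the owner of level $t-1$ by a strategy in $M^{t+1}(\lambda)$ that covers it on $M^t(\lambda)$. By (P1), the outcome stays in $U_{t-1}\subseteq U_t$. Then do the same for the other agent, who owns level $t$. We obtain a profile in $M^{t+1}(\lambda)$ with outcome in $U_t$.

By induction, some profile in $M^k(\lambda)$ has its outcome in $U_{k-1}$. This is impossible, since $f(\lambda)\notin U_{k-1}$.

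By Lemma 1.3(1), every line of the mover is covered on the whole table by a line in $M^1(\lambda)$, and we have just seen that the latter avoids $Z_\lambda$. The table has the entry $f(\psi)\in D$, and the mover ranks $D$ above all exits. So Lemma 2.5 gives a solution. ∎

## 5. Domination by Mixed Strategies

Suppose now that the input gives each agent a rational utility for each outcome in each state. Mechanisms remain deterministic, but the covering or dominating strategy may be a probability distribution, evaluated by expected utility. Define implementation accordingly.

**Theorem 5.1.** *With domination by mixed strategies, Dominance Implementation is undecidable for six agents and five states.*

Lemma 1.3 remains true with "a distribution on $S_i^t$" in place of "a member of $S_i^t$". For the induction step, consider the distributions on $S_i^{t-1}$ that cover a given strategy on $S^{t-1}$. They form a nonempty compact set. Choose one that maximizes the sum of the expected utilities over the opponents' profiles in $S^{t-1}$. Its support contains no dominated strategy, since replacing that strategy by a dominating distribution would increase the sum.

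*Proof of Theorem 5.1.* We reduce from the periodic domino problem. Take the colors and scores from the proof of Theorem 2.2, and the agents, outcomes, states and function $f$ from Section 3.1.

Extend $\varphi_\lambda$ by giving score $-N-1$ to the border colors in $B_\lambda$, score $-N-2$ to those in $Z_\lambda$, and score $-N-3$ to $o$. Let $F(z)=-2^{-z}$, which is strictly increasing and strictly concave. The utilities at $\lambda$ are:

- $F\circ\varphi_\lambda$ for the mover;
- $1$ on $Z_\lambda$, $0$ at $o$ and $-1$ on $B_\lambda$ for the tester;
- $0$ for the other agents.

At $\psi$, take any utilities representing the common preference.

**From a tiling to a mechanism.** A periodic tiling gives a solution, and we use the mechanism of Section 3.2. By (2), the improvements in Lemma 2.4 never lower a score. They strictly raise it at the entry in the border column or border row. Hence the same dominations hold, and the mechanism implements $f$ in two rounds.

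**From a mechanism to a table.** Suppose that a mechanism implements $f$. The proof of Lemma 3.4 applies with two changes.

First, $s_0$ is covered by a distribution. Since $Z_\lambda$ is exactly the set of outcomes of maximal utility for the tester, every $s$ in its support has $g(m_0,s,v_0)\in Z_\lambda$. We choose any such $s$. Second, $m'$ becomes a distribution. The inequality in (b) then holds in expected utility, and every strategy in the support of $m'$ avoids $Z_\lambda$ against $s$ and $W$.

Fixing the four testers as before gives a table $G$, not constantly $o$, in which each $\lambda$-line is covered at $\lambda$ by a distribution on lines avoiding $Z_\lambda$.

Let $X_p$ be the set of rows avoiding $Z_{\mathsf r_p}$, and $Y_q$ the set of columns avoiding $Z_{\mathsf c_q}$. The entries of $X_p\times Y_q$ lie in $C_{pq}\cup\{o\}$. For each $x\in X_p$, fix a distribution on $X_{1-p}$ that covers $x$ at $\mathsf r_{1-p}$, and draw an arc from $x$ to each row in its support. This defines a directed graph on the disjoint union $X_0\sqcup X_1$. Define a graph on $Y_0\sqcup Y_1$ in the same way.

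Call $(x,y)\in X_p\times Y_p$ *good* if $G(x,y)\ne o$. Since $o$ is the unique worst outcome for the movers, a distribution covering an entry other than $o$ must give positive weight to an entry other than $o$. Applying this first to rows and then to columns shows that a good pair exists.

**Squares are rigid.** Let $(x,y)\in X_p\times Y_p$ be good. Draw $x'$ and $y'$ independently from the distributions fixed for $x$ and $y$, and put
$$e_{00}=G(x,y),\quad e_{10}=G(x',y),\quad e_{01}=G(x,y'),\quad e_{11}=G(x',y').$$
We claim that all four entries are always colors, and that
$$\beta(e_{00})=\alpha(e_{10})=\alpha(e_{11})=\beta(e_{01}).\tag{5}$$

By Jensen's inequality, $\mathbb E F(\xi)\ge F(z)$ implies $\mathbb E\xi\ge z$, with equality only if $\xi$ is constantly $z$. Let $\lambda=\mathsf r_{1-p}$ and $\kappa=\mathsf c_{1-p}$. The definition of the scores gives $\varphi_\lambda(e_{10})=\varphi_\kappa(e_{10})$ and $\varphi_\lambda(e_{01})=\varphi_\kappa(e_{01})$, also when these entries are $o$. Therefore
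$$
\begin{aligned}
\beta(e_{00})=\varphi_\lambda(e_{00})&\le\mathbb E\,\varphi_\lambda(e_{10})\le\mathbb E\,\varphi_\kappa(e_{11}),\\
-\beta(e_{00})=\varphi_\kappa(e_{00})&\le\mathbb E\,\varphi_\kappa(e_{01})\le\mathbb E\,\varphi_\lambda(e_{11}).
\end{aligned}
$$
The last inequality of the first line is obtained by conditioning on $x'$, and that of the second by conditioning on $y'$.

The sum $\varphi_\kappa(e_{11})+\varphi_\lambda(e_{11})$ is zero when $e_{11}$ is a color, and negative when $e_{11}=o$. Adding the two lines shows that all four inequalities are equalities. By the equality case of Jensen's inequality, we always have
$$\varphi_\lambda(e_{10})=\varphi_\kappa(e_{11})=\beta(e_{00}),\qquad \varphi_\kappa(e_{01})=-\beta(e_{00}).$$
None of these values is the score of $o$, and (5) follows from the table of scores.

**From the table to a tiling.** A *move* takes a pair $(x,y)$ along one arc in each of the two graphs. We have shown that moves preserve goodness. So there is a good pair $(x_0,y_0)\in X_0\times Y_0$ whose members lie in strongly connected components $X^*$ and $Y^*$ with no outgoing arcs.

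Inside $X^*\times Y^*$, every move lies on a cycle of moves: complete each of its two arcs to a closed walk, and repeat the walks until they have the same length. Hence goodness is also preserved backwards along moves there.

Extend $x_0$ and $y_0$ to periodic walks $(x_i)_{i\in\mathbb Z}$ and $(y_j)_{j\in\mathbb Z}$. Call an even point $(i,j)$ good if $(x_i,y_j)$ is good.

If $(i,j)$ is good, then so is $(i+1,j+1)$. We check that $(i+1,j-1)$ is good too. By rigidity, $G(x_{i+1},y_j)\ne o$. So some arc $x_{i+1}\to x'$ has $G(x',y_j)\ne o$. The good pair $(x',y_j)$ is reached by a move from $(x_{i+1},y_{j-1})$, which is therefore good.

Since $(0,0)$ is good and the walks are periodic, every even point is good. By rigidity, $(i,j)\mapsto G(x_i,y_j)$ is a periodic coloring satisfying (3). As in the proof of Theorem 2.2, it yields a periodic tiling. ∎

## Conclusion

The social choice functions implementable by finite dominance solvable mechanisms admit no effective characterization on general finite environments. This holds for every order of elimination, and for domination by pure or by mixed strategies. Limiting the agents to a fixed number $k\ge2$ of rounds does not restore decidability, even for two agents with strict preferences.

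Is the problem decidable for strict preferences and unboundedly many rounds? Neither of our arguments applies. In Lemma 3.4, one row must improve on another against all columns at once, and the indifference of the column agent keeps all columns available. In Theorem 4.1, the bound on the number of rounds has the same effect. Without either, a mechanism might deal with the columns one at a time and discard each afterwards.

Our instances also have few states, and their functions are not Pareto efficient. We do not know whether the problem is decidable for efficient functions, or for functions defined on all profiles of strict preferences. Nor do we know whether fewer than six agents suffice in Theorem 3.1. Its proof needs a separate tester for each type, because a strategy fixed for one test must survive in the other three.
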